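\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=.9in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\wh}{\widehat}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\Inc}{\mathsf{Inc}}
\newcommand{\Max}{\mathsf{Max}}
\newcommand{\Drop}{\mathsf{Drop}}
\newcommand{\Rise}{\mathsf{Rise}}
\newcommand{\Back}{\mathsf{Back}}
\newcommand{\algbox}[1]{\par\medskip\noindent\fbox{\begin{minipage}{.97\textwidth}#1\end{minipage}}\par\medskip}

\title{Estimating Distances Between Structured Distributions:\\
Optimal Algorithms via Virtual Samples}
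\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many samples it takes to estimate the distance between two
unknown structured distributions on the line. For every $k\ge2$ and every
$\eps$ below an absolute constant, $\Theta(k/(\eps^2\log k))$ samples are
necessary and sufficient to estimate each of the following to within $\pm\eps$:
\begin{enumerate}
\item the $\A_k$ distance between two \emph{arbitrary} distributions, which is
the largest $L_1$ discrepancy visible on a partition into $k$ intervals;
\item the total variation distance between two $k$-histograms with unknown
breakpoints, or between two mixtures of $k$ Gaussians;
\item the error of the best union of $k$ intervals, under an arbitrary
distribution of noisy labeled examples.
\end{enumerate}
The lower bounds are inherited from a domain of $k$ points. The upper bounds
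are new, and improve on the $O(k/\eps^2)$ samples used by learning. Thus not
knowing where two distributions cross costs only a constant factor in
estimation, although it is known to cost a polynomial factor in closeness
testing. The same algorithm beats the learning bound for piecewise polynomial,
log-concave and $k$-modal distributions.

The main tool is a calculus of sampling procedures with signed weights. It
lets us run adaptive, recursive algorithms on small parts of the line as though
we had $\log k$ times as many samples.
\end{abstract}

\section{Introduction}

Learning a distribution on $k$ points to within total variation distance $\eps$
takes $\Theta(k/\eps^2)$ samples. Estimating the distance between two such
distributions takes only $\Theta(k/(\eps^2\log k))$
\cite{VV11a,VV11b,JHW18,CJKL22}. One can therefore measure how far apart two
distributions are before one can describe either of them.

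On a huge or continuous domain these bounds are of no use, and some structure
must be assumed. Daskalakis, Diakonikolas, Servedio, Valiant and Valiant
\cite{DDSVV13} asked how much structure helps in identity testing, closeness
testing and distance estimation. They gave nearly tight answers for $k$-modal
distributions with small $k$, and proposed doing the same for other classes.
For the two testing problems, Diakonikolas, Kane and Nikishkin
\cite{DKN15a,DKN15b} did this for the standard univariate classes all at once.
They work with the \emph{$\A_k$ distance} \cite{DL01},
\[
\|p-q\|_{\A_k}=\sup\sum_{i=1}^k|p(I_i)-q(I_i)|,
\]
where the supremum is over partitions of $\R$ into $k$ possibly empty
intervals. It equals $\|p-q\|_1$ whenever $p-q$ changes sign fewer than $k$
times, so a bound for $\A_k$ gives a bound for every class whose members cross
rarely.

Distance estimation has had no such general answer. The estimators that save a
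factor of $\log k$ rely on $\|p-q\|_1$ being a sum over known domain elements.
The $\A_k$ distance is instead a maximum over unknown partitions, and $o(k)$
samples miss most of the $k$ parts altogether. This ignorance can be expensive:
it raises the cost of closeness testing from $k^{2/3}$ to $k^{4/5}$
\cite{CDVV14,DKN15b}. One might expect it to wipe out the much smaller
logarithmic saving in estimation. We show that it does not.

\subsection{Our results.}

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $0<\eps\le1$. There is an algorithm that draws
$O(k/(\eps^2\log k))$ samples from arbitrary distributions $p,q$ on $\R$ and,
with probability at least $2/3$, estimates $\|p-q\|_{\A_j}$ to within $\pm\eps$
for all $j\le k$ simultaneously. For $\eps$ below an absolute constant, this
many samples are necessary even for $j=k$ alone and with $q$ known.
\end{theorem}

No relation between $k$ and $\eps$ is assumed, and the algorithm looks only at
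the relative order of its samples. As usual, taking medians reduces the failure
probability to $\delta$ at the price of a factor $O(\log(1/\delta))$.

\begin{corollary}\label{cor:table}
The upper and lower bounds in Table~\ref{tab} hold.
\end{corollary}

\begin{table}[h]
\centering\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|c|c|}\hline
\bf Quantity estimated&\bf By learning&\bf Our upper bound&\bf Lower bound\\\hline\hline
$\A_k$ distance, arbitrary $p,q$&$k/\eps^2$&$\frac{k}{\eps^2\log k}$&matching\\\hline
Error of the best union of $k$ intervals&$k/\eps^2$&$\frac{k}{\eps^2\log k}$&matching\\\hline
$\dtv$, $k$-histograms&$k/\eps^2$&$\frac{k}{\eps^2\log k}$&matching\\\hline
$\dtv$, mixtures of $k$ Gaussians&$k/\eps^2$&$\frac{k}{\eps^2\log k}$&matching\\\hline
$\dtv$, $k$ polynomial pieces of degree $d\ge1$&$kd/\eps^2$&$\frac{kd}{\eps^2\log(kd)}$&--\\\hline
$\dtv$, mixtures of $k$ log-concave densities&$k/\eps^{5/2}$&$\frac{k}{\eps^{5/2}\log(k/\eps)}$&--\\\hline
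$\dtv$, $k$-modal distributions on $[n]$&$k\log n/\eps^3$&$\frac{k\log n}{\eps^3\log(k\log(n)/\eps)}$&--\\\hline
\end{tabular}
\caption{Sample sizes, up to absolute constants, for additive error $\eps$ when
everything is unknown. We do not claim that the last three rows are tight.}
\label{tab}
\end{table}

\noindent{\bf Comparison with prior work.}
The ``by learning'' column follows from uniform convergence
\cite{DL01,CDSS14,ADLS17}. We know of no better earlier bound for its first six
rows, even for constant $\eps$. For the last row, \cite{DDSVV13} obtained
$O(k^2\eps^{-4}+\eps^{-4}k\log n/\log(k\log n))$ by first learning a partition
on which both distributions are nearly flat, and asked whether such a partition
can be found from $o(k)$ samples. Our estimator does not need to find one. The
testers of \cite{DKN15a,DKN15b,DKN17} use fewer samples than ours, but they do
not estimate the distance.

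Unions of intervals have been studied in property testing since \cite{KR00}.
With label queries, their error can be estimated using a number of labels
independent of $k$ \cite{BH18} (see also \cite{BBBY12}). With random examples
from an unknown distribution, the published bounds were $\Omega(k/(\eps\log k))$
\cite{BFH21,FH23} and the learning bound. The second row settles the estimation
problem in that model.

\subsection{Techniques.}

\noindent{\bf Virtual samples.}
We allow a procedure to attach a possibly negative weight to its output,
provided that the weighted law of the output is a true probability
distribution. Such procedures compose like ordinary randomized algorithms. With
weights as large as $e^\kappa$, we can measure an interval, or draw a point from
it, as if we had $\kappa$ times as many samples. Averaging over about $k$
disjoint parts of the line removes the variance that the weights introduce, so
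we can afford $\kappa=\Theta(\log k)$. Signed weights of this kind are used in
quantum simulation \cite{PWB15,TBG17}, and our measuring step is kernel
deconvolution \cite{SC90}. Trading bias for polynomially large variance is the
source of the logarithmic saving in \cite{LNS99,CL11,VV11b,OSW16,JHW18}, where
the target is a sum or integral of a pointwise function.

\medskip\noindent{\bf Making the distance local.}
The $\A_k$ distance is determined by the depths of the deepest valleys in the
difference of the two cdfs. These depths are the one-dimensional case of
topological persistence \cite{ELZ02,BMSW17}. After a Lagrangian relaxation,
their sum telescopes along any binary tree of intervals. We show that each term
depends on only four Lipschitz statistics of the path. At each scale only
$O(k)$ terms are nonzero, and two more statistics certify that the others
vanish.

\medskip\noindent{\bf Finding a maximum without reading every part.}
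Each statistic is a maximum over a path, and can be computed recursively from
$B$ subintervals. The subintervals are $B$ times lighter, but reading all of
them multiplies $B$ weights together. This cancels the gain, and errors then
build up over the levels of the recursion. A Chebyshev polynomial, as in the
approximation of OR \cite{NS94}, lets us select the largest of $B$ values while
reading only $O(\sqrt B\log B)$ of them. The recursion then contracts, which
gives the exact rate. This step is modeled on quantum maximum finding
\cite{DH96,HMW03}, but our algorithm is classical.

\section{Notation and Preliminaries}

\subsection{Notation.}\label{sec:notation}

A \emph{labeled distribution} is the law of a pair $(X,Y)\in\R\times\{\pm1\}$.
Write $\nu(S)=\E[Y\one(X\in S)]$. Let $T_j$ be the supremum of $\nu(S)$ over
unions $S$ of a left half-line and $j$ intervals, any of which may be empty.
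All our upper bounds come from the following statement.

\begin{theorem}\label{thm:profile}
For $k\ge2$ and $0<\eps\le1$, there is an algorithm that draws
$O(k/(\eps^2\log k))$ samples from any labeled distribution and, with
probability at least $9/10$, estimates all of $T_0,\dots,T_k$ to within
$\pm\eps$. It uses only the labels and the relative order of the samples.
\end{theorem}

We break ties between samples at random. Since only order is used, the quantile
transform lets us assume in the analysis that $X$ is uniform on $[0,1]$. The
length $|I|$ of an interval is then its probability, which the algorithm does
not know. The \emph{path} $G(x)=\nu([0,x])$ is $1$-Lipschitz, and
\begin{equation}\label{eq:T}
T_j=\max_{t_0\le\dots\le t_{2j}}\ G(t_0)-G(t_1)+G(t_2)-\dots+G(t_{2j}).
\end{equation}
(An atom becomes an interval on which $G$ is linear. The maximum can be attained
with no $t_i$ inside such an interval, so the transform preserves $T_j$.)

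Changing $G'$ by $\gamma$ in $L_1$ changes each $T_j$, and the law of a sample,
by at most $\gamma$. Letting $\gamma\to0$, we may therefore assume that $G$ is
\emph{generic}: it has finitely many linear pieces, and the absolute differences
between its values at pairs of breakpoints (including $0$ and $1$) are nonzero
and distinct.

From now on intervals are closed, and $x_+=\max(x,0)$. The letter $C$ denotes
absolute constants. A \emph{Poisson sample of rate $m$} consists of
$\mathrm{Poi}(m)$ independent draws. Its restrictions to disjoint intervals are
independent, and it can be split at random into independent Poisson samples
whose rates sum to $m$.

\subsection{Basic tools from probability and analysis.}

We use Doob's maximal inequality and Hoeffding's inequality. The latter says
that a sum of independent variables with $|Z_i|\le b_i$ deviates from its mean
by more than $t(\sum b_i^2)^{1/2}$ with probability at most $2e^{-t^2/2}$. We
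also need the Poisson mixture representation of the noncentral $\chi^2$ law, and
Bernstein's inequality.

\begin{fact}\label{fact:chi}
Let $Z\sim\mathrm{Poi}(mv)$, and given $Z$ let $\Gamma$ be a gamma variable with
shape $Z+1/2$ and scale $1$. Then $\sqrt{\Gamma/m}$ has the law of
$|\sqrt v+\mathcal N(0,\frac1{2m})|$.
\end{fact}

\begin{fact}\label{fact:bern}
If $g\in L_1(\R)$ has Fourier transform supported in $[-\Omega,\Omega]$, then
$\|g'\|_1\le\Omega\|g\|_1$.
\end{fact}

\subsection{Estimation for arbitrary distributions.}

The next theorem is the lower bound of Canonne, Jain, Kamath and Li for tolerant
testing, with the two tolerances a constant factor apart. It extends
\cite{VV11a,JHW18}.

\begin{theorem}[\cite{CJKL22}]\label{thm:cjkl}
For $k\ge2$ and $\eps$ below an absolute constant, estimating the $L_1$ distance
from an unknown distribution on $[k]$ to the uniform distribution within
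$\pm\eps$, with probability $2/3$, requires $\Omega(k/(\eps^2\log k))$ samples.
\end{theorem}

\section{Decomposing the Distance into Local Terms}

\subsection{Path statistics and valleys.}

For $I=[a,b]$ and $\lambda>0$, define
\begin{align*}
\Inc(I)&=G(b)-G(a),&
\Drop(I)&=\sup_{a\le x\le x'\le b}G(x)-G(x'),\\
\Max(I)&=\sup_{x\in I}G(x)-G(a),&
\Back_\lambda(I)&=\sup_{x\in I}\min\Big(G(x),\ \lambda+\inf_{[x,b]}G\Big)-G(b).
\end{align*}
A \emph{path statistic} is one of these, possibly applied after negating $G$ or
reversing the direction of $I$. Each has absolute value at most $|I|$. Each is
unchanged by adding a constant to $G$, and moves by at most $2\Delta$ if $G$ is
replaced by any function uniformly within $\Delta$ of it. Let $\Rise$ be $\Drop$
for $-G$, and put
\[
D(I)=\min(\Drop(I),\Rise(I)).
\]

A \emph{valley} of $I$ is a local minimum $w$ of $G$ in the interior of $I$. Its
depth in $I$ is
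\[
\dep_I(w)=\max\{\min(G(s),G(t))-G(w):\ s<w<t\text{ in }I,\ G\ge G(w)\text{ on }[s,t]\}.
\]
Depth can only grow when $I$ grows. Let $d_1\ge d_2\ge\cdots$ be the depths of
the valleys of $[0,1]$, followed by zeros. The next two lemmas are proved in
Appendix~\ref{app:valleys}. The first is, in substance, a standard property of
persistence on the line.

\begin{lemma}\label{lem:valleys}
For every $j$ we have $T_j=T_0+d_1+\dots+d_j$. Moreover, there is a set $\Pi$ of
at most $2k+1$ points, containing the $k$ deepest valleys (or all valleys, if
there are fewer), such that $D(I)\le d_{k+1}$ for every interval $I$ disjoint
from $\Pi$.
\end{lemma}

\subsection{Splitting an interval.}

Let $P_\lambda(I)=\sum_w(\dep_I(w)-\lambda)_+$, summed over the valleys of $I$.
Suppose that $I$ is split into a left part $I'$ and a right part $I''$ at a
point $c$ that is not a breakpoint of $G$. Put
\[
J_\lambda(I)=P_\lambda(I)-P_\lambda(I')-P_\lambda(I'').
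\]
Each valley makes a nonnegative contribution to $J_\lambda(I)$. Let $h'$ and
$h''$ be the maxima of $G-G(c)$ on $I'$ and $I''$. Let $b'=\Back_\lambda(I')$,
and let $b''$ be $\Back_\lambda$ of $I''$ reversed. All four are path statistics.

\begin{lemma}\label{lem:J}
We have $P_\lambda(I)\le|I|\,\one(|I|>\lambda)$, and
\[
J_\lambda(I)=\min(h',h'')-\min(b',b'')\le(D(I)-\lambda)_+.
\]
\end{lemma}

Given estimates of the six statistics $h',h'',b',b'',\Drop(I),\Rise(I)$, define
the \emph{node estimate}
\[
V=\min\Big(\big(\min(\wh h',\wh h'')-\min(\wh b',\wh b'')\big)_+,\ (\wh D-\lambda)_+\Big).
\]
If all six errors are at most $\Delta$, Lemma~\ref{lem:J} gives, for any $\eta>0$,
\begin{equation}\label{eq:node}
V\ge0,\qquad|V-J_\lambda(I)|\le2\Delta,\qquad
V\le(\Delta-\eta)_+\le\min\Big(\Delta,\frac{\Delta^8}{\eta^7}\Big)
\ \text{ if }D(I)\le\lambda-\eta.
\end{equation}

\subsection{Summing over a tree.}

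Consider a finite binary tree of intervals, obtained from $[0,1]$ by repeated
splits at non-breakpoints.

\begin{lemma}\label{lem:account}
Let $j\le k$ and $\lambda\ge\eta>0$. Suppose that each internal node $I$ carries
numbers $x_I,e_I\ge0$ such that
\begin{enumerate}
\item[(i)] $|x_I-J_\lambda(I)|\le e_I$ if $I$ meets $\Pi$;
\item[(ii)] $x_I\le e_I$ if $I$ misses $\Pi$ and $\lambda\ge d_{k+1}+\eta$.
\end{enumerate}
Let $\mathcal E=\sum_Ie_I+\sum_{\text{leaves }K}|K|\,\one(|K|>\eta)$. Then
\[
j\lambda+\sum_Ix_I\ \ge\ T_j-T_0-\mathcal E.
\]
If $d_{j+1}+\eta\le\lambda\le d_{j+1}+2\eta$, then also
$j\lambda+\sum_Ix_I\le T_j-T_0+\mathcal E+2j\eta$.
\end{lemma}

\begin{proof}
Let $w$ be one of the $j$ deepest valleys, of depth $d_i$, and let $K$ be its
leaf. All nodes containing $w$ meet $\Pi$. The contributions of $w$ to their
terms $J_\lambda$ telescope to $(d_i-\lambda)_+-(\dep_K(w)-\lambda)_+$. All other
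contributions, and all $x_I$, are nonnegative. By (i) and the bound on
$P_\lambda(K)$ in Lemma~\ref{lem:J}, we get
$\sum x_I\ge\sum_{i\le j}(d_i-\lambda)-\mathcal E$. Lemma~\ref{lem:valleys} now
gives the first claim.

For the second claim, (i) and (ii) give
$\sum x_I\le\sum J_\lambda(I)+\mathcal E\le P_\lambda([0,1])+\mathcal E$. Finally,
$P_\lambda([0,1])\le\sum_{i\le j}(d_i-d_{j+1})$ and
$j\lambda\le jd_{j+1}+2j\eta$.
\end{proof}

\section{Virtual Procedures}

The intervals given to a procedure have as endpoints either earlier sample
points or the ends of the line, so membership can be decided by comparisons.

\begin{definition}
A \emph{virtual procedure} on $I$, of \emph{rate} $m$ and \emph{cost} $\kappa$,
is a randomized algorithm that reads the part of a Poisson sample of rate $m$
lying in $I$. It returns an output $\omega$ and a real weight $W$ with
$|W|\le e^\kappa$. We require that, for every labeled distribution, the signed
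measure $S\mapsto\E[W\one(\omega\in S)]$ be a probability measure. We call it the
\emph{virtual law}, and write $\E^*$ and $\|\cdot\|_8^*$ for expectation and the
$L_8$ norm under it.
\end{definition}

Thus $\E[Wf(\omega)]=\E^*f(\omega)$ for bounded $f$, and in particular $\E W=1$.
An ordinary algorithm is a virtual procedure of cost $0$. There are two ways to
combine procedures. In both we multiply the weights, and the stated law follows
from independence and Fubini's theorem.
\begin{itemize}
\item \emph{In sequence.} Run procedures on independent samples, choosing each
according to the earlier outputs. Rates add and costs add. The virtual law is
the usual composition of the individual virtual laws.
\item \emph{In parallel.} Run procedures of rate $m$ on non-overlapping
intervals, using one common sample. The rate stays $m$ and costs add. The outputs
are independent under the virtual law.
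\end{itemize}
We may therefore analyze a combination as an ordinary randomized algorithm, and
keep track of rate and cost separately. The next two lemmas are proved in
Appendix~\ref{app:prim}.

\begin{lemma}\label{lem:prim}
For all $m,\kappa>0$ there are virtual procedures of rate $m$ on $I$ with the
following properties.
\begin{enumerate}
\item \textsc{Weigh}$(m,\kappa)$ has cost $\kappa$. For a given label $y$, it
estimates $v=\Pr[X\in I,\,Y=y]$ with
$\|\wh v-v\|_8^*\le C\big(\sqrt{v/(m\kappa)}+1/(m\kappa)\big)$.
\item \textsc{Draw}$(m,\kappa)$ has cost $\kappa+2$. Under its virtual law it
either fails or returns a uniform point of $I$. It succeeds with probability at
most $m\kappa|I|$, and fails with probability at most $4/(m\kappa|I|)$.
\end{enumerate}
\end{lemma}

We also use an ordinary estimate of the path on $I=[a,b]$. Given a Poisson sample
of rate $m$, let $\wh G_I(x)$ be $1/m$ times the sum of the labels in $[a,x]$. If
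$I$ contains fewer than four sample points, set $\wh G_I\equiv0$ instead. Let
$\Delta_I=\sup_{x\in I}|\wh G_I(x)-G(x)+G(a)|$.

\begin{lemma}\label{lem:emp}
For all $m$ and $I$ we have $\|\Delta_I\|_8\le C\sqrt{|I|/m}$.
\end{lemma}

The key lemma says that cost $\kappa$ is worth a factor $\kappa$ in samples for
every path statistic.

\begin{lemma}\label{lem:key}
For each path statistic $F$ and all $m>0$ and $\kappa\ge0$, there is a virtual
procedure of rate $m$ and cost $\kappa$ whose output satisfies, on every
interval $I$,
\[
\|\wh F-F(I)\|_8^*\le C\sqrt{\frac{|I|}{m(1+\kappa)}}.
\]
The constant does not depend on $\lambda$, and the procedure is not told $|I|$.
\end{lemma}

We first show how Lemma~\ref{lem:key} gives Theorem~\ref{thm:profile}, and then
prove it in Section~\ref{sec:key}.

\section{From Virtual Procedures to the Estimator}

Since the algorithm estimates $T_j$ for all $j\le k$, we may assume that $k$
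exceeds any fixed constant. It is enough to achieve error $O(\eps)$ and then
rescale $\eps$. Put
\begin{gather*}
L=\ln k,\qquad M=k/\eps^2,\qquad m=M/L,\qquad\kappa=L/100,\\
\eta=\eps/k,\qquad\rho=\eta k^{1/4},\qquad
n_0=\lfloor k/L\rfloor,\qquad n_1=\lceil kL^2\rceil.
\end{gather*}
Given a split interval $I$ and a value of $\lambda$, the procedure \textsc{Node}
estimates the six statistics by Lemma~\ref{lem:key}, each with rate $m/6$ and
cost $\kappa/6$, and returns the node estimate $V$. It has rate $m$ and cost
$\kappa$. Its largest error $\Delta$ satisfies
\begin{equation}\label{eq:virt}
\|\Delta\|_8^*\le C\sqrt{|I|/M}.
\end{equation}

\subsection{The \textsc{Estimate-Profile} algorithm.}

Each of Steps 1--5 uses one fresh sample. All calls within a step share that
sample, but use independent coins.

\algbox{\textsc{Estimate-Profile}

{\bf Inputs:} $k$, $\eps$; sample access to a labeled distribution.
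\begin{enumerate}
\item Compute $\wh G=\wh G_{[0,1]}$ at rate $m$. Let $\wh T_j$ be the value of
\eqref{eq:T} for $\wh G$. Let $\Lambda$ be the set of positive multiples of
$\eta$ within $k^2\eta$ of $\wh T_{j+1}-\wh T_j$ for some $0\le j\le k$.
\item Draw $\lceil m\rceil$ points and build a tree $\T$: in order of arrival,
the $i$th point splits the current leaf $I_i$ that contains it. Call $I_i$ a
\emph{middle} node if $n_0<i\le n_1$, and an \emph{outer} node otherwise.
\item For each internal node $I$ and $\lambda\in\Lambda$, let $U_I(\lambda)$ be
the node estimate computed from $\wh G_I$, at rate $m$.
\item For each middle node $I$ and $\lambda\in\Lambda$, run \textsc{Node}. Let
$W$ be its weight, and let $\widetilde V$ be the point of
$[U_I(\lambda)-\rho,\,U_I(\lambda)+\rho]$ closest to its output. Put
$Z_I(\lambda)=W\cdot(\widetilde V-U_I(\lambda))$.
\item If $\eps>L^{-2}$, run \textsc{Descend} (below) for each leaf $K$ and
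$\lambda\in\Lambda$, and let $Z_K(\lambda)$ be its output times its weight.
Otherwise put $Z_K(\lambda)=0$.
\item Let $S(\lambda)$ be the sum of all $U_I(\lambda)$, $Z_I(\lambda)$ and
$Z_K(\lambda)$. Estimate $T_j$ by
$\wh T_0+\min_{\lambda\in\Lambda}(j\lambda+S(\lambda))$.
\end{enumerate}}

Step 5 is needed because, for large $\eps$, there are too few real points to make
the leaves short. Imagine extending $\T$ for $R=\lceil3\ln L\rceil$ rounds. In
round $r$, each current leaf is independently given the outcome of
\[
\textsc{Draw}(0.9^{R-r}m,\ 0.9^{R-r}\kappa)
\]
under its virtual law, and is split at the returned point if there is one. Call
the resulting random tree $\T^+$. When $\eps\le L^{-2}$, let $\T^+=\T$. The
algorithm never builds $\T^+$. It samples one of its nodes instead.

\algbox{\textsc{Descend}

{\bf Inputs:} a leaf $K$ of $\T$; $\lambda$.
\begin{enumerate}
\item Choose $r\in[R]$ and bits $\beta_1,\dots,\beta_{r-1}$ uniformly. Set $I=K$.
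\item For $s=1,\dots,r-1$, call the round-$s$ \textsc{Draw} on $I$. If it
succeeds, replace $I$ by its left or right part according to $\beta_s$. If it
fails and $\beta_s=1$, return $0$.
\item Call the round-$r$ \textsc{Draw} on $I$, and return $0$ if it fails.
Otherwise split $I$ at the returned point, let $V$ be the output of
\textsc{Node}, and return $R\,2^{r-1}\min(V,\rho)$.
\end{enumerate}}

Each leaf present before round $r$ corresponds to exactly one bit string. So the
virtual mean of \textsc{Descend} is the expected sum of $\E^*\min(V,\rho)$ over
the nodes of $\T^+$ that are split inside $K$. Its rate is at most $11m$, and its
cost is at most $11\kappa+2R$.

The whole algorithm draws $O(m)$ samples in expectation. We stop it if it exceeds
a large constant times $m$, which happens with probability $o(1)$.

\subsection{The size of the error terms.}

For $A>0$, define
\[
e_A(I)=\begin{cases}
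\sqrt{|I|/A}&\text{if $I$ meets }\Pi,\\
\min\big(\sqrt{|I|/A},\ (|I|/A)^4/\eta^7\big)&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{lem:tree}
Each of the following has expectation $O(\eps)$:
\begin{enumerate}
\item[(a)] the sum of $e_M(I)$ over the internal nodes of $\T^+$;
\item[(b)] the sum of $e_m(I)$ over the outer nodes of $\T$;
\item[(c)] the sum of $|K|\,\one(|K|>\eta)$ over the leaves of $\T^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Continue the insertions of Step 2 forever. Fix $x$, and let $K_i(x)$ be the leaf
containing $x$ just before the $i$th insertion. If $|K_i(x)|>t$, then one of the
two intervals of length $t/2$ next to $x$ lies in $[0,1]$ and has received no
point. This has probability at most $2(1-t/2)^{i-1}$. Hence
$\E|K_i(x)|^\alpha=O(i^{-\alpha})$ for each fixed $\alpha>0$. The next point falls
in $K_i(x)$ with probability $|K_i(x)|$, so
\begin{equation}\label{eq:mom}
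\E|I_i|^\alpha=O(i^{-\alpha}),\quad
\E\big[|I_i|^\alpha\one(x\in I_i)\big]=O(i^{-\alpha-1}),\quad
\E\!\!\sum_{K\text{ leaf of }\T}\!\!|K|^{\alpha+1}=O(m^{-\alpha}).
\end{equation}
Since $|\Pi|\le2k+1$, it follows that for every $n\ge1$
\[
\E\sum_{i\le n}e_A(I_i)\le C\sqrt{\frac nA},\qquad
\E\sum_{i>n}e_A(I_i)\le C\Big(\frac k{\sqrt{nA}}+\frac1{n^3A^4\eta^7}\Big).
\]
For $A=M$ and $n=k$, all three terms on the right are $O(\eps)$. A successful
\textsc{Draw} returns a uniform point, so $\T^+$ can be coupled to be a subtree of
the infinite tree. This proves (a). For (b), take $A=m$, with $n=n_0$ in the
first bound and $n=n_1$ in the second.

For (c), suppose first that $\eps\le L^{-2}$. By \eqref{eq:mom} the expectation is
at most
\[
\E\sum|K|^4/\eta^3=O((m\eta)^{-3})=O(\eps^3L^3)=O(\eps).
\]
Otherwise, let $\phi_r$ be the expectation of $\sum|K|^2$ over the leaves after
round $r$. Then $\phi_0=O(L/M)$. A uniform split multiplies $|K|^2$ by $2/3$ on
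average. By the failure bound for \textsc{Draw}, and because $\sum|K|=1$,
\[
\phi_r\le\frac23\phi_{r-1}+\frac4{0.81^{R-r}m\kappa}.
\]
As $(2/3)^R\le1/L$ and $2/3<0.81$, we get $\phi_R=O(1/M)$. The expectation in (c)
is at most $\phi_R/\eta=O(\eps)$.
\end{proof}

\subsection{Performance of \textsc{Estimate-Profile}: proof of
Theorem~\ref{thm:profile}.}

\noindent{\bf The grid.}
By Lemma~\ref{lem:emp}, with probability $0.99$ we have
$\Delta_{[0,1]}=O(m^{-1/2})$ in Step 1. Then $|\wh T_0-T_0|=O(\eps)$. Also, for
$j\le k$, the difference $\wh T_{j+1}-\wh T_j$ is within
$(4k+4)\Delta_{[0,1]}=O(\eta k^{3/2}\sqrt L)$ of $d_{j+1}$. So $\Lambda$ contains
a point of $[d_{j+1}+\eta,\,d_{j+1}+2\eta]$ for every $j\le k$. In all cases
$|\Lambda|=O(k^3)$.

\medskip\noindent{\bf Three likely events.}
Call the leaves present after $n_0$ insertions \emph{blocks}. Each of the
following holds with probability $1-o(1)$.
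\begin{enumerate}
\item[(E1)] In Step 3, every middle node has $4\Delta_I\le\rho$. By
Lemma~\ref{lem:emp} and \eqref{eq:mom}, this fails with probability
$O(\sum_{i>n_0}i^{-4}m^{-4}\rho^{-8})=O(L^7/k)$.
\item[(E2)] If $\eps>L^{-2}$, every leaf of $\T$ has length at most $\rho$. This
fails with probability $O(m^{-7}\rho^{-8})=L^{O(1)}/k$.
\item[(E3)] The sum over blocks of the squared number of middle nodes in the
block is at most $kL^6$. Two given later points share a block with probability
$O(1/n_0)$, so this sum has expectation $O(n_1+n_1^2/n_0)=O(kL^5)$.
\end{enumerate}
Condition on an outcome of Steps 1--3 satisfying these events. Let
$\bar S(\lambda)$ be the conditional mean of $S(\lambda)$.

\medskip\noindent{\bf Fluctuations.}
We have $|Z_I|\le e^\kappa\rho$, and the sums of the $Z_I$ over different blocks
are independent. If $\eps>L^{-2}$, there are $O(kL^3)$ leaves. Their variables
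$Z_K$ are independent and satisfy
$|Z_K|\le R2^Re^{11\kappa+2R}\rho=k^{0.11}L^{O(1)}\rho$. Apply Hoeffding's
inequality with $t=L$ to both sums, using (E3) for the first, and take a union
bound over $\Lambda$. With probability $1-o(1)$,
\begin{equation}\label{eq:fluct}
\max_{\lambda\in\Lambda}|S(\lambda)-\bar S(\lambda)|
\le\sqrt k\cdot k^{0.11}L^{O(1)}\rho=\eps k^{-0.14}L^{O(1)}\le\eps.
\end{equation}

\noindent{\bf The mean.}
Since weights have mean $1$, $\bar S(\lambda)$ is the expectation over $\T^+$ of
$\sum_Ix_I$, where
\[
x_I=\begin{cases}
U_I(\lambda)&\text{for outer nodes,}\\
\E^*\widetilde V&\text{for middle nodes,}\\
\E^*\min(V,\rho)&\text{for nodes split in the extension.}
\end{cases}
\]
For a middle node, \eqref{eq:node} and (E1) give
$|U_I(\lambda)-J_\lambda(I)|\le4\Delta_I\le\rho$. For a node of the extension,
(E2) gives $J_\lambda(I)\le|I|\le\rho$. In both cases the truncated estimate lies
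between $V$ and $J_\lambda(I)$. So truncation preserves all three properties in
\eqref{eq:node}; for the last one, note that $J_\lambda(I)=0$ in that case.

If $I$ misses $\Pi$ and $\lambda\ge d_{k+1}+\eta$, then $D(I)\le\lambda-\eta$ by
Lemma~\ref{lem:valleys}. Hence, by \eqref{eq:node} and \eqref{eq:virt}, the
hypotheses of Lemma~\ref{lem:account} hold for every $\lambda\in\Lambda$ with the
following choices, which do not depend on $\lambda$.
\begin{itemize}
\item At middle and extension nodes, $e_I=Ce_M(I)$.
\item At outer nodes, $e_I=4\Delta_I$ if $I$ meets $\Pi$, and
$e_I=(2\Delta_I-\eta)_+$ otherwise. Given the tree, this has expectation at most
$Ce_m(I)$ by Lemma~\ref{lem:emp}.
\end{itemize}
Let $\bar{\mathcal E}$ be the average over $\T^+$ of the resulting quantity
$\mathcal E$. Before conditioning, Lemma~\ref{lem:tree} gives
$\E\bar{\mathcal E}=O(\eps)$. So $\bar{\mathcal E}=O(\eps)$ with probability
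$0.99$. Averaging both inequalities of Lemma~\ref{lem:account} over $\T^+$, we get
for every $j\le k$
\[
\Big|\min_{\lambda\in\Lambda}\big(j\lambda+\bar S(\lambda)\big)-(T_j-T_0)\Big|
\le\bar{\mathcal E}+2k\eta=O(\eps).
\]
Together with \eqref{eq:fluct} and the bound on $\wh T_0$, this shows that all
outputs have error $O(\eps)$ with probability $0.98-o(1)$. \qed

\section{Estimating Path Statistics: Proof of Lemma~\ref{lem:key}}\label{sec:key}

In this section $m$ and $\kappa$ are arbitrary, and we write
\[
M=m(1+\kappa),\qquad u=M|I|,\qquad\sigma=\sqrt{|I|/M}.
\]
Thus $|I|=\sigma\sqrt u$ and $1/M=\sigma/\sqrt u$. All probabilities refer to
virtual laws. Negating labels and reversing order handle the variants of each
statistic. If $\kappa$ is at most a constant $\kappa_0$, we evaluate the statistic
on $\wh G_I$. By Lemma~\ref{lem:emp} the error is at most
$C\sqrt{1+\kappa_0}\,\sigma$. So assume that $\kappa>\kappa_0$, where $\kappa_0$ is
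chosen large below.

\subsection{Increments.}

Call \textsc{Draw} seven times. If fewer than four calls succeed, output $0$.
Otherwise call \textsc{Weigh} for each label and output the difference. Give each
call the parameters $(m/9,\kappa/18)$. The total cost is at most $\kappa$ once
$\kappa\ge28$.

Suppose $u\ge1$. We output $0$ with probability $O(u^{-4})$, and the error is then
at most $\sigma\sqrt u$. Otherwise the error has norm $O(\sigma+1/M)=O(\sigma)$.
Suppose instead $u<1$. Outputting $0$ gives error at most $\sigma$. We weigh with
probability $O(u^4)$, and the error then has norm $O(\sigma/\sqrt u)$. In both
cases the eighth moment of the error is $O(\sigma^8)$. This proves the lemma for
$\Inc$.

\subsection{The \textsc{Select} procedure.}

Let $B$ be a large constant and put $\ell=\lceil3\sqrt B\ln B\rceil$. Let
$\mathcal C_\ell$ be the Chebyshev polynomial of degree $\ell$. Define a
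probability distribution on $\{0,\dots,B-1\}$ by
\[
\psi(r)\ \propto\ \mathcal C_\ell\big(1+2(1-r)/B\big)^2.
\]
The right side is at most $1$ for $r\ge1$. For $r=0$ we have
$\mathcal C_\ell(1+2/B)\ge\frac12(1+2/\sqrt B)^\ell\ge B^3/2$. Hence
$\psi(0)\ge1-B^{-4}$.

Given numbers $x_1,\dots,x_B$, say that $j$ \emph{beats} $i$ if $x_j>x_i$, with
ties broken by index. The \emph{rank} of $i$ is the number of indices that beat
it.

\begin{lemma}\label{lem:select}
Suppose we have $B$ virtual procedures of rate $m'$ and cost $\kappa'$, with real
outputs, on non-overlapping intervals. There is a virtual procedure
\textsc{Select}, of rate $m'$ and cost $(2\ell+1)\kappa'+\ln A_B$, where $A_B$
depends only on $B$, with the following virtual law. Draw $x_1,\dots,x_B$
independently from the $B$ virtual laws, draw $r\sim\psi$ independently, and
output the $x_i$ whose index has rank $r$.
\end{lemma}

\begin{proof}
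Since $\psi$ is a polynomial of degree $2\ell$, we can write
$\psi(r)=\sum_{s\le2\ell}\alpha_s\binom rs$. Then
\[
\psi(\text{rank of }i)=\sum_{S\subseteq[B]\setminus\{i\},\ |S|\le2\ell}
\alpha_{|S|}\prod_{j\in S}\one(j\text{ beats }i).
\]
Let $A_B$ be the sum of $|\alpha_{|S|}|$ over all these pairs $(i,S)$. Choose a
pair with probability $|\alpha_{|S|}|/A_B$, and run only the procedures in
$S\cup\{i\}$, in parallel. Output $x_i$. As the weight, take the product of their
weights times $A_B\,\mathrm{sign}(\alpha_{|S|})\prod_{j\in S}\one(j\text{ beats }i)$.
The weighted expectation of a bounded function $f$ of the output is
$\sum_i\E^*[\psi(\text{rank of }i)f(x_i)]$. The ranks are a permutation of
$0,\dots,B-1$, so this is the claimed law.
\end{proof}

\subsection{The \textsc{Path-Statistic} algorithm.}

We treat $\Max$ first, and then $\Drop$ and $\Back_\lambda$. Cut $I$ into cells
$Q_i=[a_{i-1},a_i]$ for $i=1,\dots,B$. Directly from the definitions,
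\begin{align*}
\Max(I)&=\max_i\big(\Max(Q_i)+G(a_{i-1})-G(a_0)\big),\\
\Drop(I)&=\max_i\max\Big(\Drop(Q_i),\ \max_{[a_0,a_{i-1}]}G-\min_{Q_i}G\Big),\\
\Back_\lambda(I)&=\max_i\min\Big(\Back_\lambda(Q_i)+G(a_i)-G(a_B),\
\lambda+\min_{[a_i,a_B]}G-G(a_B)\Big).
\end{align*}
In each case $F(I)=\max_i\varphi_i(F(Q_i))$, where $\varphi_i$ is $1$-Lipschitz and
is determined by at most $3B$ statistics that we have already treated. For $\Max$
these are the increments of the cells. For the other two they are the increments,
together with $\Max$ of $G$ and of $-G$ on the cells. Substituting estimates for
them gives a $1$-Lipschitz function $\wh\varphi_i$, which is uniformly within
twice the sum of their errors of $\varphi_i$.

\algbox{\textsc{Path-Statistic}

{\bf Inputs:} statistic $F$; interval $I$; rate $m$; cost $\kappa>\kappa_0$. Put
$\kappa'=\kappa/(10(2\ell+1))$.
\begin{enumerate}
\item Call \textsc{Draw}$\big(\frac m{5(B+2)},\frac\kappa{10(B+2)}\big)$ on $I$ a
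total of $B+2$ times. If fewer than $B-1$ calls succeed, return $0$. Otherwise cut
$I$ into cells at the first $B-1$ points returned.
\item Estimate the earlier statistics, each with rate $m/(15B)$ and cost
$\kappa/(15B)$, to obtain the functions $\wh\varphi_i$. Below, to \emph{evaluate}
cell $i$ means to estimate $F(Q_i)$ recursively at rate $m/5$ and apply
$\wh\varphi_i$.
\item Evaluate all cells in parallel, each at cost $\kappa/(5B)$. Let $i_0$ be a
cell with the largest value.
\item Evaluate cell $i_0$ afresh at cost $\kappa'$, obtaining $x'$.
\item Apply \textsc{Select} to the $B$ procedures that evaluate a cell at cost
$\kappa'$, obtaining $x^*$. Return $\max(x',x^*)$.
\end{enumerate}}

Step 5 almost always finds the best cell. Steps 3 and 4 limit the damage when it
does not. If $\kappa_0\ge\max(20(B+2),10\ln A_B)$, each step has rate at most
$m/5$ and cost at most $\kappa/5$.

\subsection{Performance of \textsc{Path-Statistic}.}

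We show that the error has norm at most $C_*\sigma$, for a constant $C_*$ fixed
below. Every recursive call has cost at most $\kappa/2$, so we can use induction on
the least $j\ge0$ with $\kappa\le2^j\kappa_0$. Below, $C_B$ denotes constants that
depend on $B$ and on the earlier statistics, but not on $C_*$.

Step 1 returns $0$ only after four failures. This has probability at most
$\min(1,C_Bu^{-4})$ and gives error at most $\sigma\sqrt u$, so it contributes at
most $C_B\sigma$ to the norm. Condition on this not happening. The cut points are
then independent and uniform, so
\begin{equation}\label{eq:spacing}
\E^*\sum_i|Q_i|^4=\frac{24\,|I|^4}{(B+1)(B+2)(B+3)}\le\frac{24\,|I|^4}{B^3}.
\end{equation}
Put $f_i=\wh\varphi_i(F(Q_i))$ and $f=\max_if_i$. By the guarantees for the
earlier statistics, $\|f-F(I)\|_8^*\le C_B\sigma$.

Let $\xi_3$ be the largest error of the recursive calls in Step 3, and $\xi_4$ the
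error of the call in Step 4. Let $\xi_5$ be the largest error of the $B$ calls in
the virtual law of Step 5, and let $r$ be the selected rank. The output is always
at most $f+\max(\xi_4,\xi_5)$. If $r=0$, it is at least $x^*\ge f-\xi_5$. In any
case it is at least $x'\ge f_{i_0}-\xi_4\ge f-2\xi_3-\xi_4$. Therefore
\begin{equation}\label{eq:rec}
|\text{output}-f|\le\xi_4+\xi_5+2\xi_3\,\one(r\ne0).
\end{equation}

Consider a call on $Q_i$ of rate $m/5$ and cost $\kappa/z$, where $z\ge2$. Since
$1+\kappa/z\ge(1+\kappa)/z$, by induction its error has eighth moment at most
$C_*^8(5z|Q_i|/M)^4$. Summing over the cells and using \eqref{eq:spacing}, the
largest error among such calls has norm at most $4C_*\sqrt z\,B^{-3/8}\sigma$.

For $\xi_4$ and $\xi_5$ we have $z=10(2\ell+1)=O(\sqrt B\ln B)$. For $\xi_3$ we
have $z=5B$, but the event $r\ne0$ is independent of $\xi_3$ and has probability at
most $B^{-4}$, which contributes a factor $B^{-1/2}$ to the norm. By
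\eqref{eq:rec},
\[
\|\wh F-F(I)\|_8^*\le C_B\sigma+C\big(B^{-1/8}\sqrt{\ln B}+B^{-3/8}\big)C_*\sigma.
\]
Choose $B$ so that the last term is at most $C_*\sigma/2$. Then fix $\kappa_0$.
Finally take $C_*\ge2C_B$, large enough to cover the base case $\kappa\le\kappa_0$.
This closes the induction and proves Lemma~\ref{lem:key}. \qed

\section{Applications and Lower Bounds}

\noindent{\bf Unions of intervals.}
Let $U_j$ be the supremum of $\nu(S)$ over unions of $j$ intervals. Form a new
labeled distribution that uses the given one with probability $0.2$. Give it two
extra atoms of mass $0.4$ to the left of everything else, the first labeled $+1$
and the second $-1$. A set that contains the first atom but not the second has
value at most $0.4+0.2U_j$, and this bound is approached. Every other set has
value at most $0.2$. So the new distribution has $T_j=0.4+0.2U_j$, and
Theorem~\ref{thm:profile} estimates $U_0,\dots,U_k$. The best union of $j$
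intervals has classification error $\Pr[Y=1]-U_j$, and $\Pr[Y=1]$ can be estimated
from $O(1/\eps^2)$ samples. This gives the upper bound in the second row of
Table~\ref{tab}.

\medskip\noindent{\bf The $\A_k$ distance.}
Choose $Y$ uniformly. Draw $X$ from $p$ if $Y=1$ and from $q$ otherwise, so that
$\nu=(p-q)/2$. Since $\nu(\R)=0$, the distance $\|p-q\|_{\A_k}$ is four times the
supremum of $\nu(S)$ over sets whose indicator changes value at most $k-1$ times.
Hence
\[
\|p-q\|_{\A_{2j+2}}=4\max\big(T_j(\nu),T_j(-\nu)\big),\qquad
\|p-q\|_{\A_{2j+1}}=4\max\big(U_j(\nu),U_j(-\nu)\big).
\]
Four runs of the algorithm, with the failure probability reduced by taking
medians, give the upper bound in Theorem~\ref{thm:main}.

\medskip\noindent{\bf Structured classes.}
Suppose that $p$ and $q$ are each within $\eps/4$ in $L_1$ of functions whose
difference has constant sign on each of $s$ intervals partitioning the domain.
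Then $\|p-q\|_1-\eps\le\|p-q\|_{\A_s}\le\|p-q\|_1$. So $O(s/(\eps^2\log s))$
samples suffice to estimate $\dtv(p,q)$. The remaining upper bounds in
Table~\ref{tab} come from the following values of $s$.
\begin{itemize}
\item For $k$ polynomial pieces of degree $d\ge0$, we have $s=O(k(d+1))$.
\item A nontrivial linear combination of $2k$ Gaussian densities with distinct
variances has at most $4k-2$ zeros \cite{KMV10}. After perturbing the variances,
$s=O(k)$ for Gaussian mixtures.
\item A log-concave density is within $\eps/4$ of a function with
$O(\eps^{-1/2})$ linear pieces \cite{DKS16}. So $s=O(k/\sqrt\eps)$ for mixtures of
$k$ of them.
\item A monotone distribution on $[n]$ is within $\eps/4$ of a histogram with
$O(\log(n)/\eps)$ pieces \cite{Bir87,DDSVV13}. So $s=O(k\log(n)/\eps)$ for
$k$-modal distributions.
\end{itemize}

\noindent{\bf Lower bounds.}
Let $p$ be a distribution on $[k]$ and let $q$ be uniform on $[k]$. Then
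$\|p-q\|_{\A_k}=\|p-q\|_1$, and both are $k$-histograms. For the labeled
distribution above, the best union of $k$ intervals has error $(1-\dtv(p,q))/2$.
Adding Gaussian noise of small variance to the samples turns $p$ and $q$ into
mixtures of $k$ Gaussians, and changes their distance by an arbitrarily small
amount. Theorem~\ref{thm:cjkl} therefore gives the lower bounds in the first four
rows. This completes the proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:table}.

\section{Conclusions}

On the line, estimating the distance between distributions that cross $k$ times
costs the same, up to a constant factor, as on a known domain of $k$ points. Our
constants are very large, and we have not optimized the running time, so a
practical estimator with the same rate remains to be found.

Virtual procedures make sense on any domain, but our decomposition into local
terms uses the order of the line. The natural next question is whether the
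distance defined by unions of $k$ axis-aligned rectangles in the plane can be
estimated from $o(k)$ samples.

\appendix

\section{Proofs of Lemmas~\ref{lem:valleys} and~\ref{lem:J}}\label{app:valleys}

We count level crossings, as in the crossing formula for truncated variation
\cite{Loc17}. Fix $\lambda>0$. At level $y$, call $x$ \emph{high} if
$G(x)\ge y+\lambda$ and \emph{low} if $G(x)\le y$. A \emph{dip} of $I$ is an open
subinterval that has high endpoints, contains no high point, and contains a low
point. Let $N_I(y)$ be the number of dips.

The lowest point of a dip is a valley $w$ with
$G(w)\le y\le G(w)+\dep_I(w)-\lambda$. Conversely, from such a valley one reaches a
high point on each side without going below $G(w)$, so it is the lowest point of a
dip. Lowest points are unique because $G$ is generic. Hence
\begin{equation}\label{eq:cross}
P_\lambda(I)=\int_\R N_I(y)\,dy.
\end{equation}

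\begin{proof}[Proof of Lemma~\ref{lem:valleys}]
Write $N=N_{[0,1]}$. For $t_0\le\dots\le t_{2j}$, let
\[
H(y)=\#\{i:t_{2i}\text{ is high}\}-\#\{i:t_{2i-1}\text{ is not low}\}
-\one(T_0\ge y+\lambda).
\]
Between two successive high points of even index there is a point of odd index,
which either is not low or lies in a dip. So $H(y)\le N(y)$. The integral of $H$
is the alternating sum in \eqref{eq:T} minus $T_0+j\lambda$. By \eqref{eq:cross},
\begin{equation}\label{eq:dual}
T_j\le T_0+j\lambda+P_\lambda([0,1]).
\end{equation}

Suppose that $j\ge1$ and $d_j>0$, and take $d_{j+1}<\lambda<d_j$. The right side of
\eqref{eq:dual} is then $T_0+d_1+\dots+d_j$. Let the points of odd index be the $j$
deepest valleys. Let the points of even index maximize $G$ on the $j+1$ pieces
that these valleys cut out. We show that $H(y)\ge N(y)$, which gives equality in
\eqref{eq:dual}.

The lowest point of any dip has depth at least $\lambda$, so it is a chosen
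valley. \emph{Mark} these points, and also mark the chosen valleys that are not
low. From any marked point $w$, one reaches a high point on each side without going
below $G(w)$. So there is a high point before the first marked point and another
after the last. There is also one between any two successive marked points, found
by starting from the higher of the two. Thus, if any point is marked, the number of
high points of even index exceeds the number of marked points, and $H(y)\ge N(y)$.
If no point is marked, then $N(y)=0$ and $H(y)\ge0$.

The case $j=0$ is trivial. If $j$ exceeds the number of valleys, let
$\lambda\to0$ in \eqref{eq:dual} and use that $T_j$ is nondecreasing in $j$.

Finally, let $\Pi$ be the optimal sequence just constructed for $j=k$, or for $j$
equal to the number of valleys if that is smaller. An interval $I$ disjoint from
$\Pi$ lies in one gap of this sequence, or beyond one of its ends. Inserting two
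suitable points of $I$ increases the alternating sum by $\Drop(I)$ or by
$\Rise(I)$, according to the parity of the gap. So
$D(I)\le T_{j+1}-T_j=d_{k+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:J}]
Every dip contains a point where $G=y+\lambda/2$. So the integral in
\eqref{eq:cross} is at most the total variation of $G$ on $I$, which is at most
$|I|$. No depth in $I$ exceeds $|I|$, so $P_\lambda(I)=0$ when $|I|\le\lambda$.

The dips of $I$ are those of $I'$, those of $I''$, and possibly one containing $c$.
So $J_\lambda(I)$ is the measure of the set of levels at which a dip contains $c$.
Write $z=y+\lambda-G(c)$. Both parts contain a high point exactly when
$z\le\min(h',h'')$. By the definition of $\Back_\lambda$, the part $I'$ contains a
high point $x$ with no low point in $[x,c]$ if $z<b'$, and contains no such point
if $z>b'$. The same holds for $I''$ and $b''$. A dip contains $c$ exactly when both
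parts have a high point and, on at least one side, a low point lies between $c$ and
the nearest high point. Up to endpoints, this says that
\[
\min(b',b'')<z<\min(h',h'').
\]
Since $b'\le h'$ and $b''\le h''$, the formula for $J_\lambda(I)$ follows.

For any $z$ in this range, the dip around $c$ contains a point $x$ with
$G(x)-G(c)\le z-\lambda$. The maximizers of $G$ on $I'$ and $I''$ are high, so they
lie on either side of $x$. Hence $D(I)\ge\min(h',h'')-z+\lambda$. Letting $z$
decrease to $\min(b',b'')$ gives $D(I)\ge J_\lambda(I)+\lambda$ whenever
$J_\lambda(I)>0$.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:prim} and~\ref{lem:emp}}\label{app:prim}

\begin{proof}[Proof of Lemma~\ref{lem:prim}]
Put $\Omega=\sqrt{m\kappa}$.

\smallskip\noindent\textsc{Weigh}. Let $g$ be the probability density proportional
to $(\sin(x/20)/x)^{20}$. It is even, has a finite sixteenth moment, and has
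Fourier transform supported in $[-1,1]$. Let $g_\Omega(x)=\Omega g(\Omega x)$, and
define
\[
h=\sum_{j\ge0}\frac1{j!}\Big(\frac{-1}{4m}\Big)^jg_\Omega^{(2j)}.
\]
By Fact~\ref{fact:bern}, $\|h\|_1\le e^{\Omega^2/(4m)}\le e^\kappa$. The Fourier
transform of $h$ at $t$ is $e^{t^2/(4m)}$ times that of $g_\Omega$. So the
convolution of $h$ with $\mathcal N(0,\frac1{2m})$ is $g_\Omega$.

Let $Z\sim\mathrm{Poi}(mv)$ be the number of sample points in $I$ with label $y$.
Generate $\Gamma$ as in Fact~\ref{fact:chi}, and independently generate $\xi$ with
density $|h|/\|h\|_1$. Output $\wh v=(\sqrt{\Gamma/m}+\xi)^2$ with weight
$\|h\|_1\,\mathrm{sign}\,h(\xi)$. Because $h$ is even and the output is a square,
the absolute value in Fact~\ref{fact:chi} has no effect. The virtual law is
therefore that of $(\sqrt v+\zeta/\Omega)^2$ with $\zeta\sim g$. The error is
$2\sqrt v\,\zeta/\Omega+\zeta^2/\Omega^2$, which has the claimed norm.

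\smallskip\noindent\textsc{Draw}. Now let $v=|I|$, let $Z$ count all sample points
in $I$, and generate $\Gamma$ from $Z$ as before. Let $\tau$ be independent, with
the triangular density on $[-\Omega,\Omega]$. Define
\[
c(n)=\E\Big[e^{\tau^2/(4m)}\cos\big(\tau\sqrt{\Gamma/m}\big)\ \Big|\ Z=n\Big].
\]
This function does not depend on $v$, and $|c(n)|\le e^{\kappa/4}$. By
Fact~\ref{fact:chi},
\[
\E\,c(Z)=\E\cos(\tau\sqrt v)
=\Big(\frac{\sin(\Omega\sqrt v/2)}{\Omega\sqrt v/2}\Big)^2=:\pi(v).
\]
Letting $v\to0$ shows that $c(0)=1$.

With probability $1/2$, output ``fail'' with weight $2c(Z)$. Otherwise output a
uniformly chosen sample point of $I$ with weight $2(1-c(Z))$. If there is no such
point, this weight is zero and we output ``fail.'' The weight is at most
$4e^{\kappa/4}\le e^{\kappa+2}$ in absolute value. Given any value $Z\ge1$, the
chosen point is uniform in $I$. So the virtual law fails with probability
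$\pi(v)$, and otherwise returns a uniform point. Finally,
$1-\pi(v)\le\Omega^2v$ and $\pi(v)\le4/(\Omega^2v)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:emp}]
Let $u=m|I|$, and let $Z\sim\mathrm{Poi}(u)$ count the sample points in $I$. We
must show that $\E(m\Delta_I)^8=O(u^4)$.

Suppose $u\ge1$. The running sum of labels minus its mean is a martingale. The
cumulants of its final value are at most $u$ in absolute value, so that value has
eighth moment $O(u^4)$. Doob's inequality gives the same bound for the supremum.
The event $Z<4$ has probability $O(u^{-4})$, and on it $m\Delta_I\le u$.

Suppose $u<1$. Then $m\Delta_I\le u+Z\,\one(Z\ge4)$, and
$\E[Z^8\one(Z\ge4)]=O(u^4)$.
\end{proof}

\begin{thebibliography}{DDSVV13}\small
\bibitem[ADLS17]{ADLS17} J. Acharya, I. Diakonikolas, J. Li, L. Schmidt. Sample-optimal density estimation in nearly-linear time. SODA 2017.
\bibitem[BBBY12]{BBBY12} M.-F. Balcan, E. Blais, A. Blum, L. Yang. Active property testing. FOCS 2012.
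\bibitem[BFH21]{BFH21} E. Blais, R. Ferreira Pinto Jr., N. Harms. VC dimension and distribution-free sample-based testing. STOC 2021.
\bibitem[BH18]{BH18} A. Blum, L. Hu. Active tolerant testing. COLT 2018.
\bibitem[Bir87]{Bir87} L. Birg\'e. On the risk of histograms for estimating decreasing densities. Ann. Statist., 1987.
\bibitem[BMSW17]{BMSW17} U. Bauer, A. Munk, H. Sieling, M. Wardetzky. Persistence barcodes versus Kolmogorov signatures: detecting modes of one-dimensional signals. Found. Comput. Math., 2017.
\bibitem[CDSS14]{CDSS14} S. Chan, I. Diakonikolas, R. Servedio, X. Sun. Efficient density estimation via piecewise polynomial approximation. STOC 2014.
\bibitem[CDVV14]{CDVV14} S. Chan, I. Diakonikolas, G. Valiant, P. Valiant. Optimal algorithms for testing closeness of discrete distributions. SODA 2014.
\bibitem[CJKL22]{CJKL22} C. Canonne, A. Jain, G. Kamath, J. Li. The price of tolerance in distribution testing. COLT 2022. arXiv:2106.13414.
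\bibitem[CL11]{CL11} T. Cai, M. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. Ann. Statist., 2011.
\bibitem[DDSVV13]{DDSVV13} C. Daskalakis, I. Diakonikolas, R. Servedio, G. Valiant, P. Valiant. Testing $k$-modal distributions: optimal algorithms via reductions. SODA 2013. arXiv:1112.5659.
\bibitem[DH96]{DH96} C. D\"urr, P. H{\o}yer. A quantum algorithm for finding the minimum. arXiv:quant-ph/9607014.
\bibitem[DKN15a]{DKN15a} I. Diakonikolas, D. Kane, V. Nikishkin. Testing identity of structured distributions. SODA 2015.
\bibitem[DKN15b]{DKN15b} I. Diakonikolas, D. Kane, V. Nikishkin. Optimal algorithms and lower bounds for testing closeness of structured distributions. FOCS 2015.
\bibitem[DKN17]{DKN17} I. Diakonikolas, D. Kane, V. Nikishkin. Near-optimal closeness testing of discrete histogram distributions. ICALP 2017.
\bibitem[DKS16]{DKS16} I. Diakonikolas, D. Kane, A. Stewart. Efficient robust proper learning of log-concave distributions. arXiv preprint, 2016.
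\bibitem[DL01]{DL01} L. Devroye, G. Lugosi. \emph{Combinatorial Methods in Density Estimation}. Springer, 2001.
\bibitem[ELZ02]{ELZ02} H. Edelsbrunner, D. Letscher, A. Zomorodian. Topological persistence and simplification. Discrete Comput. Geom., 2002.
\bibitem[FH23]{FH23} R. Ferreira Pinto Jr., N. Harms. Distribution testing under the parity trace. arXiv:2304.01374.
\bibitem[HMW03]{HMW03} P. H{\o}yer, M. Mosca, R. de Wolf. Quantum search on bounded-error inputs. ICALP 2003.
\bibitem[JHW18]{JHW18} J. Jiao, Y. Han, T. Weissman. Minimax estimation of the $L_1$ distance. IEEE Trans. Inform. Theory, 2018.
\bibitem[KMV10]{KMV10} A. Kalai, A. Moitra, G. Valiant. Efficiently learning mixtures of two Gaussians. STOC 2010.
\bibitem[KR00]{KR00} M. Kearns, D. Ron. Testing problems with sublearning sample complexity. J. Comput. System Sci., 2000.
\bibitem[LNS99]{LNS99} O. Lepski, A. Nemirovski, V. Spokoiny. On estimation of the $L_r$ norm of a regression function. Probab. Theory Related Fields, 1999.
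\bibitem[Loc17]{Loc17} R. {\L}ochowski. On a generalisation of the Banach indicatrix theorem. Colloq. Math., 2017.
\bibitem[NS94]{NS94} N. Nisan, M. Szegedy. On the degree of Boolean functions as real polynomials. Comput. Complexity, 1994.
\bibitem[OSW16]{OSW16} A. Orlitsky, A. T. Suresh, Y. Wu. Optimal prediction of the number of unseen species. PNAS, 2016.
\bibitem[PWB15]{PWB15} H. Pashayan, J. Wallman, S. Bartlett. Estimating outcome probabilities of quantum circuits using quasiprobabilities. Phys. Rev. Lett., 2015.
\bibitem[SC90]{SC90} L. Stefanski, R. Carroll. Deconvoluting kernel density estimators. Statistics, 1990.
\bibitem[TBG17]{TBG17} K. Temme, S. Bravyi, J. Gambetta. Error mitigation for short-depth quantum circuits. Phys. Rev. Lett., 2017.
\bibitem[VV11a]{VV11a} G. Valiant, P. Valiant. Estimating the unseen: an $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. STOC 2011.
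\bibitem[VV11b]{VV11b} G. Valiant, P. Valiant. The power of linear estimators. FOCS 2011.
\end{thebibliography}

\end{document}
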